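# THE SHARP THRESHOLD FOR SPIN COVARIANCES IN THE SHERRINGTON–KIRKPATRICK MODEL WITH ARBITRARY EXTERNAL FIELD

Claude

*Autonomous unpublished manuscript*

We determine the inverse temperature $\beta_*$ up to which the covariance matrix of the Sherrington–Kirkpatrick model is bounded in all external fields simultaneously. It is the point where the TAP functional ceases to be convex, and $0.6\le\beta_*<0.65$. Below $\beta_*$, in every field, the TAP equations give the magnetization up to a bounded Euclidean error, the covariances obey a limit theorem, and Glauber dynamics mixes in $O(N\log N)$ steps. Above $\beta_*$, some field produces a covariance matrix of norm of order $N$ and exponentially slow mixing.

Nous déterminons le seuil $\beta_*$ en deçà duquel la matrice de covariance des spins reste bornée pour tous les champs externes à la fois. Ce seuil est celui de la convexité de la fonctionnelle TAP. Il sépare aussi, pour le pire champ, le mélange rapide du mélange exponentiellement lent.

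## 1. Introduction

Let $(g_{ij})_{1\le i<j}$ be independent standard Gaussian variables. Let $G$ be the symmetric $N\times N$ matrix with zero diagonal and entries $g_{ij}/\sqrt N$. For $\beta>0$ put $J=\beta G$ and $\theta=\beta^2/N$. An external field is any vector $h\in\mathbb R^N$. The Gibbs measure on $\{-1,1\}^N$ is

$$\mu_h(\sigma)=Z(h)^{-1}\exp\big(\tfrac12\sigma\cdot J\sigma+h\cdot\sigma\big).$$

Its averages are written $\langle\cdot\rangle_h$, and $\gamma(h)$ is the matrix of the covariances $\gamma_{ij}(h)=\langle\sigma_i\sigma_j\rangle_h-\langle\sigma_i\rangle_h\langle\sigma_j\rangle_h$. A step of Glauber dynamics resamples a uniformly chosen spin given the others. The mixing time is the number of steps needed to come within total variation distance $1/4$ of $\mu_h$ from every starting point.

Thouless, Anderson and Palmer (TAP) [28] describe $\mu_h$ through the function $\Gamma(m)-h\cdot m$ on $[-1,1]^N$, where

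$$\Gamma(m)=\sum_i\iota(m_i)-\frac12m\cdot Jm-\frac\theta4(N-|m|^2)^2,\qquad \iota(x)=\sum_\pm\frac{1\pm x}2\log\frac{1\pm x}2 .$$

The minimizer should be the magnetization, and $\gamma(h)$ should be the inverse of the Hessian

$$A(m)=U^{-1}-J+bI-2\theta\,mm^\top,\qquad u_i=1-m_i^2,\quad U=\operatorname{diag}(u),\quad b=\theta\sum_iu_i .$$

For a constant field and small $\beta$, Hanen [20] found the limit law of $\sqrt N\gamma_{ij}$, which is in general not Gaussian. Later work turned to the whole matrix. TAP equations for its entries were obtained in [1]. Its norm was bounded in [8, 14] for $h=0$ and $\beta<1$, and in [9] for a constant field under Talagrand's conditions for replica symmetry. Lopatto [23] showed that replica symmetry holds up to the de Almeida–Thouless line.

For dynamics and for conditioning, one wants bounds that hold for all fields at once, including fields that depend on the disorder, since fixing some spins creates such a field on the others. Functional inequalities with this uniformity were proved for $\beta<1/4$ in [2, 5, 12, 16], up to $\beta\approx0.295$ in [3], and for $\beta<1/2$ by Wang [29] (see also [19]). The spectral gap theorem of [7], which is stated without field, reaches $1/2+5\cdot10^{-5}$.

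At zero field, the whole range $\beta<1$ has recently been reached, for sampling in [13, 21, 22] and for the spectral gap in [25]. These works control the typical fields generated by stochastic localization. In the other direction, Gufler, Schertzer and Schmidt [18] observed that $\Gamma$ already fails to be convex at some $\beta<1$, at magnetizations chosen as functions of the disorder.

We show that this loss of convexity is a transition of the Gibbs measures themselves, and that it is exactly where the uniform theory ends. Put

$$\kappa_N(\beta)=\inf_{m\in(-1,1)^N}\lambda_{\min}(A(m)).$$

When $\kappa_N(\beta)>0$, let $m(h)$ be the unique minimizer of $\Gamma(m)-h\cdot m$. It is the unique solution of the TAP equations $m=\tanh(h+Jm-bm)$. Throughout, *eventually* means almost surely for all large $N$.

**THEOREM 1.1.** *The functions $\kappa_N$ converge almost surely to a deterministic continuous function with a unique zero $\beta_*$, and $0.6\le\beta_*<0.65$.*

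(i) *If $\beta<\beta_*$, there is $C=C(\beta)$ such that eventually, for all $h\in\mathbb R^N$,*

$$|\langle\sigma\rangle_h-m(h)|\le C,\qquad\|\gamma(h)\|\le C,$$

*and the mixing time is at most $CN\log N$. Moreover, for all $h$ and all $f\ge0$,*

$$\operatorname{Ent}_{\mu_h}f\le C\sum_i\langle\operatorname{Ent}_if\rangle_h,\tag{1}$$

*where $\operatorname{Ent}_i$ is the entropy under the conditional law of $\sigma_i$ given the other spins.*

(ii) *If $\beta>\beta_*$, there is $c=c(\beta)>0$ such that eventually some $h\in\mathbb R^N$ has $\|\gamma(h)\|\ge cN$ and mixing time at least $e^{cN}$.*

Below the threshold, Hanen's law holds for a single realization of the disorder and in all fields at once.

**THEOREM 1.2.** *Let $\beta<\beta_*$. Eventually $\sup_h\|\gamma(h)-A(m(h))^{-1}\|_F\le CN^{1/4}$. Put $U_i=1-\langle\sigma_i\rangle_h^2$ and let $z$ be standard Gaussian. For every bounded Lipschitz $\varphi$, almost surely,*

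$$\sup_{h\in\mathbb R^N}\bigg|\frac1{N^2}\sum_{i\ne j}\bigg[\varphi\big(\sqrt N\gamma_{ij}(h)\big)-E_z\,\varphi\bigg(\frac{\beta\,z\,U_iU_j}{\sqrt{1-\beta^2N^{-1}\sum_kU_k^2}}\bigg)\bigg]\bigg|\longrightarrow0 .$$

**REMARK 1.3.** The field constructed in (ii) depends on the disorder, so there is no conflict with the results at zero or constant field. Part (ii) shows that those results cannot be made uniform in the field. We make no claim at $\beta=\beta_*$, and we have no closed form for $\beta_*$.

*Notation.* We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms, and $\|\cdot\|_p$ for the entrywise $\ell^p$ norm. A vector is $O(a)$ if its Euclidean norm is at most $Ca$. Constants may depend on $\beta$, but never on $N$, on the field or on a set of sites. For $1\le n\le N$ let

$$\varepsilon_n=\sqrt{(n/N)\log(eN/n)}\le1 .$$

We constantly use the following standard bounds on principal submatrices (Appendix A). Eventually,

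$$\|G\|\le3,\qquad\|G_S\|\le7\varepsilon_{|S|}\quad\text{for all nonempty }S.\tag{2}$$

For (i), we show that the TAP solution nearly satisfies the law of total expectation when one spin is fixed. The errors at the different sites cancel in their sum, because of the Onsager term. An induction on the number of free spins then gives a bounded error, with no prior information on the Gibbs measure. For (ii), we show that near $\beta_*$ the Hessian has at most one small eigenvalue. A geometric argument converts this into a free energy barrier along a hyperplane.

Several ideas come from earlier work. The principle that a stable TAP Hessian should give a bounded covariance underlies [9, 13, 25]. Following the TAP solution along a localization process goes back to [15]. Our induction is in the spirit of trickle-down arguments [26], and the small norms in (2) are exploited in [4]. Other borrowings are indicated where they occur.

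Section 2 constructs $\beta_*$. Section 3 gives resolvent estimates that are uniform in $m$. Sections 4 and 5 prove the two parts of Theorem 1.1, and Section 6 proves Theorem 1.2. Appendix A collects known tools, and Appendix B contains two deferred proofs.

## 2. The Hessian of the TAP functional

For $|v|^2=N$ write

$$Q_\beta(v,m)=v\cdot A(m)v=\sum_i\frac{v_i^2}{u_i}+\beta^2\sum_iu_i-\frac{2\beta^2}N(m\cdot v)^2-\beta\,v\cdot Gv .$$

**THEOREM 2.1.** (a) *Almost surely, $\kappa_N$ converges locally uniformly on $[0,\infty)$ to a deterministic continuous function $\kappa$. There is $\beta_*\in[0.6,0.65)$ such that $\kappa>0$ on $[0,\beta_*)$ and $\kappa<0$ on $(\beta_*,\infty)$.*

(b) *If $\beta>\beta_*$, there is $\zeta>0$ such that eventually two points $m^1,m^2$ of the open cube satisfy*

$$\Gamma\big(\tfrac{m^1+m^2}2\big)\ge\tfrac12\Gamma(m^1)+\tfrac12\Gamma(m^2)+\zeta N .$$

(c) *There is an absolute constant $c_0>0$ such that, under (2), for all $\beta\in[1/2,1]$, all $m$ and all orthonormal $v,w$,*

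$$v\cdot A(m)v+w\cdot A(m)w\ge\min\{1,\,2\kappa_N(\beta)+2c_0\}.$$

We use two lemmas. The first is proved in Appendix B, and the second at the end of this section.

**LEMMA 2.2.** *The limit $\kappa$ is positive on $[0,0.6)$, and $\kappa(0.65)<0$.*

**LEMMA 2.3.** *There is an absolute constant $a_0>0$ with the following property. If (2) holds, $\beta\le1$, $|v|^2=N$ and $Q_\beta(v,m)\le N/2$, then $\|v\|_1\ge a_0N$ and $\sum_iu_i\ge a_0^2N/6$.*

PROOF OF THEOREM 2.1. (a) Add to $G$ an independent diagonal with $N(0,2/N)$ entries. This gives a GOE matrix $\tilde G$ with $\|\tilde G-G\|\to0$. For $|s|\le1$ put

$$V_s(x)=2\beta^2s^2+\inf_{|y|<1}\Big\{\frac{x^2}{1-y^2}+\beta^2(1-y^2)-4\beta^2sxy\Big\},\qquad X_N(s)=\inf_{|v|^2=N}\Big\{\sum_iV_s(v_i)-\beta\,v\cdot\tilde Gv\Big\}.$$

Since $-2t^2=\min_{|s|\le1}(2s^2-4st)$ for $|t|\le1$, we have $\kappa_N=\min_sX_N(s)/N+o(1)$.

We now argue as Guerra and Toninelli [17]. Split the sites into blocks of sizes $N_l$, and restrict $v$ to have squared norm $N_l$ on block $l$. The covariance $2(v\cdot v')^2/N$ of the process $v\cdot\tilde Gv$ is at most $\sum_l2(v_l\cdot v_l')^2/N_l$, with equality when $v=v'$. By the Sudakov–Fernique inequality, the restricted infimum has expectation at most $\sum_lEX_{N_l}(s)$.

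In particular $EX_N(s)$ is subadditive, so $EX_N(s)/N$ converges. The variables $X_N(s)/N$ are uniformly Lipschitz in $s$, and they are $C/\sqrt N$-Lipschitz in the underlying Gaussian variables. Hence $\kappa_N(\beta)$ converges almost surely to

$$\kappa(\beta)=\min_{|s|\le1}\ \inf_N\ EX_N(s)/N .$$

The convergence is locally uniform because $|\kappa_N(\beta)-\kappa_N(\beta')|\le|\beta-\beta'|(\|G\|+2\beta+2\beta')$.

Let $\beta_*$ be the first zero of $\kappa$. By Lemma 2.2 it lies in $[0.6,0.65)$. Take $(v,m)$ with $Q_{\beta_*}(v,m)=o(N)$. We may assume $m_iv_i\ge0$ for all $i$. For $\beta>\beta_*$, define $m'$ by $\beta u_i'=\beta_*u_i$ and $m_i'v_i\ge0$. Then $\beta m_i'^2=\beta_*m_i^2+\beta-\beta_*$, so Cauchy–Schwarz gives $\beta|m_i'm_j'|\ge\beta_*|m_im_j|+\beta-\beta_*$. Only the rank-one term of $Q_\beta/\beta$ changes, and therefore

$$\frac{Q_\beta(v,m')}\beta\le\frac{Q_{\beta_*}(v,m)}{\beta_*}-\frac2N(\beta-\beta_*)\|v\|_1^2 .$$

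Lemma 2.3 now gives $\kappa(\beta)<0$.

(b) Choose $s$ and $k$ with $EX_k(s)<0$. Use the comparison above with blocks of size $k$ and at most one smaller block. By concentration, eventually there is $(v,m)$ with $\|v\|_\infty\le\sqrt k$ and $Q_\beta(v,m)\le-cN$.

Clipping the coordinates of $m$ to $[-1+\eta,1-\eta]$ increases $Q_\beta$ by at most $6\beta^2\eta N$. We do so with a small fixed $\eta$. Then $Q_\beta(v,m+tv)\le-cN/2$ for $|t|\le t_0$, where $t_0>0$ depends only on $\beta,c,\eta,k$. This quantity is the second derivative of $t\mapsto\Gamma(m+tv)$, so the points $m\pm t_0v$ satisfy (b).

(c) If $\sum u_i<a_0^2N/6$, the left side is at least $1$ by Lemma 2.3. Otherwise rescale $v,w$ to squared norm $N$ and put $z=v\cos\phi+w\sin\phi$, with $\phi$ uniform. Then $z_i=r_i\cos(\phi-\phi_i)$, where $r_i\ge0$ and $\sum r_i^2=2N$.

Let $D=\{i:|z_i|\le\beta u_i/2\}$. Define $m'$ by halving $u_i$ on $D$, keeping it elsewhere, and choosing signs so that $m_i'z_i\ge0$. Then

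$$N\kappa_N\le Q_\beta(z,m')\le Q_\beta(z,m)+\sum_{i\in D}\Big(\frac{z_i^2}{u_i}-\frac{\beta^2u_i}2\Big)\le Q_\beta(z,m)-\frac{\beta^2}4\sum_{i\in D}u_i .$$

The probability that $i\in D$ is at least $\beta u_i/(\pi(1+r_i))$. By Cauchy–Schwarz,

$$\sum_i\frac{u_i^2}{1+r_i}\ge\frac{(\sum u_i)^2}{3N}\ge\frac{a_0^4N}{108}.$$

The average of $Q_\beta(z,m)$ over $\phi$ is $\frac12(Q_\beta(v,m)+Q_\beta(w,m))$, and (c) follows. $\square$

PROOF OF LEMMA 2.3. Let $a=\|v\|_1/N\le1$. The set $S=\{i:|v_i|>1\}$ has at most $aN$ elements, and $\sum_{i\notin S}v_i^2\le aN$. By (2),

$$\tfrac12\ge Q_\beta(v,m)/N\ge1-2a^2-7\sqrt{a\log(e/a)}-6\sqrt a .$$

This bounds $a$ from below. Also $\sum v_i^2/u_i\le6N$, so $\|v\|_1^2\le6N\sum u_i$. $\square$

## 3. Tools

In this section and the next, $\beta<\beta_*$ is fixed. For a set $S$ of $n$ sites put

$$\Gamma_S(m)=\sum_{i\in S}\iota(m_i)-\frac12m\cdot J_Sm-\frac\theta4(n-|m|^2)^2,\qquad m\in[-1,1]^S .$$

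We keep $\theta=\beta^2/N$, so that $\theta n\le\varepsilon_n^2$. The Hessian of $\Gamma_S$ is $U^{-1}-K$, where

$$K=K_0+2\theta\,mm^\top,\qquad K_0=J_S-bI,\qquad b=\theta\sum_{i\in S}u_i .$$

It is the limit of the $S\times S$ block of $A$ as the other coordinates tend to $\pm1$. By Theorem 2.1(a), eventually all the $\Gamma_S$ are $c$-strongly convex, at every inverse temperature in $[0,\beta]$. Since $\|K\|\le C\varepsilon_n$, after decreasing $c$ we also have

$$I-U^{1/2}KU^{1/2}\succeq cI .\tag{3}$$

Define

$$M=U^{1/2}(I-U^{1/2}KU^{1/2})^{-1}U^{1/2},\qquad P=I+MK=(I-UK)^{-1},\qquad T=KP .$$

The matrices $M$ and $T$ are symmetric, $M$ is the inverse Hessian, and

$$P=I+UT,\qquad M=PU,\qquad\|M\|+\|P\|\le C,\qquad\|T\|\le C\varepsilon_n .\tag{4}$$

Let $M_0,P_0,T_0$ be the same matrices built from $K_0\preceq K$. They depend on $m$ only through $u$. By continuity, (3) and (4) hold for them for all $u\in[0,1]^S$. Finally put

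$$\Phi^1=\operatorname{diag}T\in\mathbb R^S,\qquad\Phi^2=\operatorname{diag}(TUT)-\theta\operatorname{Tr}(PUP^\top)\mathbf 1\in\mathbb R^S,\qquad\Phi^3=T,$$

and write $\Phi_u^k$ for the same quantities built from $K_0$.

**THEOREM 3.1.** *Eventually, at every inverse temperature in $(0,\beta]$, for every $S$ and every $m\in(-1,1)^S$,*

$$|\Phi^1|+|\Phi^2|+\|T\|_4^2\le C\varepsilon_n^2 .$$

Let $\mathcal K_S$ be the set of symmetric matrices $X$ with zero diagonal such that $\|X\|\le7\varepsilon_n$ and $I-U^{1/2}(X-bI)U^{1/2}\succeq cI$ for all $u\in[0,1]^S$. This set is closed and convex, and eventually $J_S\in\mathcal K_S$ for all $S$. We deduce the theorem from the following estimate at a fixed $u$, which is proved afterwards.

**PROPOSITION 3.2.** *Let $N$ be large. Fix $S$, $u\in[0,1]^S$ and $1\le y\le N^{1/4}$, and put $\alpha=\theta\sum u_j^2$. Outside an event of probability at most $y^{-2}$, the condition $J_S\in\mathcal K_S$ implies*

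$$|\Phi_u^1|+|\Phi_u^2|+\Big(\sum_j\Big(|P_0e_j|^2-\frac1{1-\alpha}\Big)^2\Big)^{1/2}\le Cy\,\theta n .$$

PROOF OF THEOREM 3.1. We have $P-P_0=PU(K-K_0)P_0$ and $\|K-K_0\|_F\le2\theta n$. So $P-P_0$ and $T-T_0$ have Frobenius norm at most $C\theta n$, and it suffices to treat the $\Phi_u^k$.

At inverse temperature $t\beta$, the matrices $P_0(u),T_0(u)$ equal $P_0(tu),\,tT_0(tu)$ at inverse temperature $\beta$. Thus $\Phi_u^k$ becomes $t\Phi_{tu}^k$, and it suffices to treat $\beta$ itself.

We drop the index $0$ and evaluate everything at the Frobenius projection of $J_S$ onto $\mathcal K_S$. The projection is $1$-Lipschitz. On $\mathcal K_S$, the derivatives in a symmetric direction $Y$ with zero diagonal satisfy

$$\dot T=P^\top YP,\qquad\dot P=U\dot T,\qquad\operatorname{diag}\dot T=\operatorname{diag}(TUYP+YUT).$$

The differential in $u$ is $dT=T\,dU\,T-\theta(\operatorname{Tr}dU)P^\top P$. Hence, from $\|\cdot\|_\infty$ to the operator norm, $u\mapsto T$ is $C\varepsilon_n$-Lipschitz and $u\mapsto P$ is $C$-Lipschitz.

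Each term of $\dot\Phi_u^1$ and $\dot\Phi_u^2$ contains a factor $T$, except for the trace term, which carries a factor $\theta n$. It follows that, as functions of the variables $g_{ij}$, $\Phi_u^k$ is $\lambda_k$-Lipschitz and $\Phi_u^k-\Phi_{u'}^k$ is $\lambda_k\|u-u'\|_\infty$-Lipschitz, where

$$\lambda_1=\lambda_2=C\varepsilon_n/\sqrt N,\qquad\lambda_3=C/\sqrt N .$$

Apply Lemma A.1 with $t^2=5N\varepsilon_n^2$. With probability at least $1-3(eN/n)^{-5n}$,

$$\sup_u\Big(|\Phi_u^1-E\Phi_u^1|+|\Phi_u^2-E\Phi_u^2|+\|\Phi_u^3-E\Phi_u^3\|_4^2\Big)\le C\varepsilon_n^2 .\tag{5}$$

There are at most $(eN/n)^n$ sets of size $n$, so the failure probabilities sum to $O(N^{-3})$. Hence (5) holds eventually for all $S$.

It remains to bound the means. For each $u$, with positive probability we have at once (5), $J_S\in\mathcal K_S$, and the conclusion of Proposition 3.2 with $y=2$. Therefore $|E\Phi_u^1|+|E\Phi_u^2|\le C\varepsilon_n^2$. The law of $J_S$ and the set $\mathcal K_S$ are invariant under conjugation by diagonal sign matrices. So $E\Phi_u^3$ is diagonal, and $\|E\Phi_u^3\|_4\le|E\Phi_u^1|$. $\square$

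PROOF OF PROPOSITION 3.2. Again we drop the index $0$. Fix $j$ and let $x=(J_{ij})_{i\in S\setminus j}$. Primes denote the matrices built from the minors of $K$ and $U$ on $S\setminus j$, with $b$ unchanged. They are independent of $x$. They are bounded whenever the minors satisfy (3) and $\|K'\|\le C$, which is the case if $J_S\in\mathcal K_S$.

Put $p_j=P_{jj}=1+u_jT_{jj}$. Solving $Pe_j=e_j+UKPe_j$ off the site $j$ gives

$$(Pe_j)_{S\setminus j}=p_jM'x,\qquad(Te_j)_{S\setminus j}=p_jP'^\top x,\qquad T_{jj}=p_j(x\cdot M'x-b).\tag{6}$$

After padding with zeros, $P-P'$ has bounded norm and rank at most $3$. So the traces of $M$, $M^2$ and $PUP^\top$ differ from their primed versions by $O(1)$. For a bounded matrix $B$ independent of $x$, we have $E(x\cdot Bx-\theta\operatorname{Tr}B)^2\le C\theta^2n$.

Put $\tau=\theta\operatorname{Tr}M-b$ and $s=\theta\operatorname{Tr}M^2$. By (6) and Markov's inequality, outside an event of probability $y^{-2}$, the condition $J_S\in\mathcal K_S$ implies

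$$\begin{aligned}T_{jj}&=p_j(\tau+r_j),\\ |Pe_j|^2&=p_j^2(1+s+r_j'),\\ (TUT)_{jj}&=u_jT_{jj}^2+p_j^2\big(\theta\operatorname{Tr}(PUP^\top)+r_j''\big),\end{aligned}\tag{7}$$

with $|r|+|r'|+|r''|\le Cy\theta n$. Let $\omega=y\theta^2n^{3/2}\le N^{-1/4}$. Since $Me_j=u_jPe_j$, the second line of (7) gives

$$s=(1+s)\,\theta\sum_ju_j^2p_j^2+O(\omega).\tag{8}$$

Thus $\theta\sum u_j^2p_j^2\le1+O(\omega)$. By Cauchy–Schwarz, $|\theta\sum u_j^2p_j|\le\beta+O(\omega)<0.7$. On the other hand,

$$\tau=\theta\sum_ju_j^2T_{jj}=\tau\,\theta\sum_ju_j^2p_j+O(\omega).$$

Hence $\tau=O(\omega)$, and the first line of (7) gives $|\operatorname{diag}T|\le Cy\theta n$. The vector $(p_j-1)_j$ obeys the same bound.

The third line of (7) now bounds $\Phi_u^2$. Finally, (8) becomes $1+s=(1-\alpha)^{-1}+O(\omega)$, and the second line of (7) gives the remaining estimate. $\square$

## 4. Magnetization and covariance below the threshold

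We work on the event where (2), the strong convexity of the $\Gamma_S$ and the conclusion of Theorem 3.1 all hold. The arguments of this section are deterministic, and they are uniform over inverse temperatures in $(0,\beta]$.

For $h\in\mathbb R^S$, let $x$ be the mean of the Ising measure on $S$ with interaction $J_S$ and field $h$. Let $m$ minimize $\Gamma_S(m)-h\cdot m$.

**THEOREM 4.1.** *For all $S$ and $h$, we have $|x-m|\le C\sqrt{n/N}$.*

### 4.1. Fixing one spin

For $i\in S$ and $s=\pm1$, let $m^{is}\in[-1,1]^S$ be the minimizer under the constraint that the $i$th coordinate equals $s$. Its other coordinates form the TAP solution on $S\setminus i$ in the field $(h_j+sJ_{ji})_j$. This is also the field obtained by conditioning the Ising measure on $\sigma_i=s$.

Put $\delta^{is}=m^{is}-m$. Let $E_i$ denote the average over $s$ with weights $(1+sm_i)/2$.

**PROPOSITION 4.2.** *Let $n\ge2$, let $R=\sum_{i\in S}E_i\delta^{is}$, and let $\Psi$ be the matrix with columns $(m^{i,+}-m^{i,-})/2$. Then*

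$$|R|\le C\varepsilon_n^2,\qquad\|\Psi-I\|\le C\varepsilon_n .$$

PROOF. Let $F(m)=J_Sm-\theta(n-|m|^2)m$. The TAP equations read $m=\tanh y$, with $y=h+F(m)$. We have exactly

$$F(m+\delta)-F(m)=K\delta+\rho(\delta),\qquad\rho(\delta)=\theta|\delta|^2m+\theta(2m\cdot\delta+|\delta|^2)\delta .\tag{9}$$

For bounded $\delta$, $\rho(\delta)=O(\theta\sqrt n)$. Put $\omega_i=\|Te_i\|_4^2+|T_{ii}|+\theta\sqrt n$. Theorem 3.1 gives

$$\sum_i\omega_i^2\le C\varepsilon_n^4 .\tag{10}$$

Write $a=s-m_i$, so that $E_ia=0$ and $E_ia^2=u_i$. Put $\eta^{is}=F(m^{is})-F(m)$. We first show that

$$\delta^{is}=aPe_i+O(\omega_i),\qquad\eta^{is}=aTe_i+\xi^{is}\quad\text{with}\quad\xi^{is}=O(\omega_i).\tag{11}$$

Consider the point $\tilde m$ with $\tilde m_i=s$ and $\tilde m_j=\tanh(y_j+aT_{ji})$ for $j\ne i$. Since $P=I+UT$, Taylor's formula gives $\tilde m-m=aPe_i+O(\omega_i)$. By (9), $F(\tilde m)-F(m)=aTe_i+O(\omega_i)$.

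The gradient of the constrained functional at $\tilde m$ has coordinates $aT_{ji}-F_j(\tilde m)+F_j(m)$, $j\ne i$. It is therefore $O(\omega_i)$. Strong convexity gives $m^{is}=\tilde m+O(\omega_i)$, and (11) follows from (9).

By (10) and (11), $\|\Psi-P\|_F\le C\varepsilon_n^2$. Together with (4), this proves the bound on $\Psi$.

We turn to $R$. Put $\phi_j(t)=\tanh(y_j+t)-m_j-u_jt$. By (9), $(I-UK)\delta^{is}=\delta^{is}-U\eta^{is}+U\rho(\delta^{is})$. The $j$th coordinate of $\delta^{is}-U\eta^{is}$ is $\phi_j(\eta_j^{is})$ if $j\ne i$, and $a-u_i\eta_i^{is}$ if $j=i$. Therefore

$$\big((I-UK)R\big)_j=-u_jE_j\eta_j^{js}+\sum_{i\ne j}E_i\phi_j(\eta_j^{is})+u_j\sum_iE_i\rho_j(\delta^{is}).\tag{12}$$

We estimate the three terms as vectors indexed by $j$.

(a) Since $E_ja=0$, the first term has coordinates $O(\omega_j)$. It is $O(\varepsilon_n^2)$ by (10).

(b) We have $|\phi_j(t)-\phi_j(t')|\le C|t-t'|(|t|+|t'|)$. Put $q_j^2=\sum_{i,s}(\xi_j^{is})^2$, so that $|q|\le C\varepsilon_n^2$. Replacing $\eta_j^{is}$ by $aT_{ji}$ changes the second term by at most $Cq_j(|Te_j|+q_j)\le Cq_j$.

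Next, $\phi_j(t)=-m_ju_jt^2+O(|t|^3)$, and

$$\sum_i|T_{ji}|^3\le|Te_j|\,\|Te_j\|_4^2\le C\omega_j .$$

Restoring the index $i=j$ also costs $O(\omega_j)$. So the second term is the vector $\big(-m_ju_j(TUT)_{jj}\big)_j$, up to $O(\varepsilon_n^2)$.

(c) By (10) and (11), the $\delta^{is}$ are bounded and

$$\sum_{i,s}|m\cdot\delta^{is}|\le C\|P^\top m\|_1+C\sqrt n\sum_i\omega_i\le Cn .$$

So the second part of $\rho$ contributes $O(\theta n)$. For the first part,

$$\theta\sum_iE_i|\delta^{is}|^2=\theta\sum_iu_i|Pe_i|^2+O(\theta\sqrt n)=\theta\operatorname{Tr}(PUP^\top)+O(\theta\sqrt n).$$

The third term is thus the vector $\big(m_ju_j\,\theta\operatorname{Tr}(PUP^\top)\big)_j$, up to $O(\theta n)$.

The main terms in (b) and (c) add up to $(-m_ju_j\Phi_j^2)_j$, which is $O(\varepsilon_n^2)$ by Theorem 3.1. Multiplying (12) by $P$ proves the proposition. $\square$

### 4.2. Induction on the number of free spins

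PROOF OF THEOREM 4.1. Let $\Delta=x-m$, and let $D_n$ be the supremum of $|\Delta|$ over all $S$ of size $n$ and all $h$. For $n=1$ we have $x=\tanh h$ and $m=\tanh(h-\theta(1-m^2)m)$, so $D_1\le\theta$.

Let $n\ge2$ and let $x^{is}$ be the mean conditioned on $\sigma_i=s$. The vector

$$\Delta^i=\sum_s\frac{1+sx_i}2\,(x^{is}-m^{is})$$

has norm at most $D_{n-1}$, and its $i$th coordinate vanishes. Since $x=\sum_s\frac{1+sx_i}2x^{is}$, we have

$$\Delta=\Delta^i+E_i\delta^{is}+\Delta_i\Psi e_i .$$

Summing over $i$ gives

$$(n-1)\Delta=\sum_i\Delta^i+R+(\Psi-I)\Delta .$$

Each coordinate of $\sum_i\Delta^i$ has at most $n-1$ nonzero terms. So $|\sum_i\Delta^i|^2\le n(n-1)D_{n-1}^2$, and Proposition 4.2 yields

$$(n-1-C\varepsilon_n)D_n\le\sqrt{n(n-1)}\,D_{n-1}+C\varepsilon_n^2 .$$

As $N\to\infty$, $\varepsilon_n/n\to0$ uniformly in $n$. Hence $d_n=D_n/\sqrt n$ satisfies

$$d_n\le(1+C\varepsilon_n/n)\big(d_{n-1}+C\varepsilon_n^2n^{-3/2}\big).$$

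Comparison with $\int_0^1t^{-1/2}\log(e/t)\,dt=6$ shows that $\sum_n\varepsilon_n/n\le6$ and $\sum_n\varepsilon_n^2n^{-3/2}\le6/\sqrt N$. Therefore $d_n\le C/\sqrt N$. $\square$

PROOF OF THEOREM 1.1(i). The first bound is Theorem 4.1 with $n=N$. By strong convexity $h\mapsto m(h)$ is $C$-Lipschitz, so

$$|\langle\sigma\rangle_{h+tv}-\langle\sigma\rangle_h|\le C\qquad\text{for }|v|=1,\ |t|\le1 .$$

This bounds the derivative of $t\mapsto\log\langle\exp(tv\cdot(\sigma-\langle\sigma\rangle_h))\rangle_h$ on $[-1,1]$. Hence $\langle\cosh(v\cdot(\sigma-\langle\sigma\rangle_h))\rangle_h\le C$, which gives $\|\gamma(h)\|\le C$. The bound holds at all inverse temperatures in $[0,\beta]$, so Proposition A.2 gives (1).

By (1), each Glauber step multiplies the relative entropy with respect to $\mu_h$ by at most $1-1/(CN)$. To obtain a mixing time independent of $h$, first run $\lceil N\log(8N)\rceil$ steps. With probability at least $7/8$, every site is selected. Let $\nu$ be the law of the configuration given this event.

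At the last update of site $i$, the outcome $\sigma_ih_i<0$ has probability at most $\min(1,e^{6\sqrt N-2|h_i|})$. Thus

$$\mathrm{KL}(\nu\,|\,\mu_h)\le-\nu(\log\mu_h)\le CN+2\sum_i|h_i|\,\nu(\sigma_ih_i<0)\le CN^{3/2}.$$

By Pinsker's inequality, $CN\log N$ further steps bring $\nu$ within $1/8$ of $\mu_h$. $\square$

## 5. Coexistence above the threshold

**THEOREM 5.1.** *Let $\beta>\beta_*$. There is $c>0$ such that eventually one can find a field $h$, a unit vector $w$ and a number $a$ with*

$$\mu_h\big(|w\cdot\sigma-a|\le c\sqrt N\big)\le e^{-cN},\qquad\mu_h\big(\pm(w\cdot\sigma-a)>c\sqrt N\big)\ge c\quad\text{for both signs.}$$

Theorem 1.1(ii) follows. The variance of $w\cdot\sigma$ is at least $c^3N$. A Glauber step changes $w\cdot\sigma$ by at most $2$, so the chain can leave either side only through the central slab. The lighter side therefore has conductance at most $e^{-cN}/c$, and the mixing time is at least $ce^{cN}/4$.

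The proof rests on two propositions. The first is proved in Appendix B. For a convex set $\mathcal C$, let $Z_{\mathcal C}(h)$ be the partition function restricted to $\sigma\in\mathcal C$.

**PROPOSITION 5.2.** *Let $\beta<1$ and $\eta>0$. Eventually, for all $h$ and all convex $\mathcal C\subset[-1,1]^N$,*

$$\log Z(h)\ge\max_m\{h\cdot m-\Gamma(m)\}-\eta N,\qquad\log Z_{\mathcal C}(h)\le\sup_{m\in\mathcal C}\{h\cdot m-\Gamma(m)\}+\eta N .$$

The second is proved at the end of this section.

**PROPOSITION 5.3.** *Let $\beta>\beta_*$ be close enough to $\beta_*$. There is $c>0$ such that eventually one can find a field $h$, a slab $\mathcal C=\{m\in[-1,1]^N:|w\cdot m-a|\le c\sqrt N\}$ with $|w|=1$, and points $m^\pm$ of the cube on opposite sides of $\mathcal C$, such that*

$$\min_{m\in\mathcal C}\{\Gamma(m)-h\cdot m\}\ge\max_\pm\{\Gamma(m^\pm)-h\cdot m^\pm\}+cN .$$

PROOF OF THEOREM 5.1. Suppose first that $\beta<1$ and that Proposition 5.3 applies. Use Proposition 5.2 with $\eta=c/4$ in the field $h+\lambda w$. In the lower bound, choose the point $m^\pm$ favoured by the sign of $\lambda$. This gives

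$$\mu_{h+\lambda w}(\mathcal C)\le e^{-cN/2}\qquad\text{for every }\lambda\in\mathbb R .$$

As $\lambda$ runs from $-\infty$ to $+\infty$, the mass passes continuously from one side of $\mathcal C$ to the other. For some $\lambda$ the two sides have equal mass, which proves the theorem in this case.

For general $\beta>\beta_*$, choose such a value $\beta_1\in(\beta_*,\beta)$ and put $n=\lfloor N\beta_1^2/\beta^2\rfloor$. The couplings among the first $n$ sites are those of the $n$-spin model at $\beta_1$, multiplied by $1+O(1/N)$. So, in the same field, the two Gibbs measures on these sites agree up to bounded factors.

Now put a very large positive field on the other $N-n$ sites. On the first $n$ sites, subtract the field that those spins exert when they all equal $1$. By continuity, the conclusion transfers from the $n$-spin model, with a smaller $c$. $\square$

PROOF OF PROPOSITION 5.3. Put $c_1=\min(1,c_0)/1000$, and take $\beta<1$ so close to $\beta_*$ that $\kappa(\beta)>-c_1$. We work with $\bar\Gamma(x)=\Gamma(\sqrt Nx)/N$ on the cube $N^{-1/2}[-1,1]^N$, which has diameter $2$. Eventually the following hold.

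- The Hessian of $\bar\Gamma$ is at least $-c_1I$.
- Its trace on every plane is at least $1000c_1$, by Theorem 2.1(c).
- $|\bar\Gamma(x)-\bar\Gamma(y)|\le L|x-y|^{1/2}$ for an absolute constant $L$, since $\iota$ is $\frac12$-Hölder.

The first property has a consequence that we use twice. Let $f$ differ from $\bar\Gamma$ by an affine function. If $z$ is a convex combination of points within distance $d$ of $z$ at which $f\le f_0$, then

$$f(z)\le f_0+c_1d^2/2 .\tag{13}$$

*Step 1: choice of a segment.* Let $p_0$ be the rescaled midpoint given by Theorem 2.1(b). Subtract from $\bar\Gamma$ an affine function supporting its convex envelope at $p_0$. We obtain $f\ge0$ with $f(p_0)\ge\zeta$, and $p_0$ is a convex combination $\sum\lambda_kx^k$ of zeros of $f$. By (13), the diameter $D(\epsilon)$ of $\{f\le\epsilon\}$ lies in $[\sqrt\zeta,2]$ for all $\epsilon\ge0$.

Choose $\delta_0\in(0,1]$ with $\delta_0+2L(\delta_0/c_1)^{1/4}\le\zeta$, and put $\Lambda=64/\delta_0$. The diameter can halve only a bounded number of times. So there is $\epsilon=\Lambda^{-k}$, with $2\le k\le k_0(\zeta)$, such that

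$$D(\Lambda\epsilon)\le2D(\epsilon).$$

Let $x^-,x^+\in\{f\le\epsilon\}$ be at distance $D=D(\epsilon)$. If they lie in a common facet of the cube, move both slightly inward. This lowers $f$, because $\iota'$ is infinite at $\pm1$. We may thus assume that the open segment between them lies in the open cube.

Let $\ell=[x^-,x^+]$, let $w$ be its unit direction, and let $\delta=\max_\ell f=f(p)$. Since $\ell$ is a diameter, every point of $\{f\le\epsilon\}$ projects orthogonally into $\ell$.

*Step 2: low points are close to the segment.* Suppose that $x$ projects onto $z\in\ell$ and that $d=|x-z|\le2D$. We claim that

$$c_1d^2\le\max\{\delta,f(x)\}.\tag{14}$$

Take $z'\in\ell$ with $|z'-z|=d/4$. The right triangle $xzz'$ has squared diameter $17d^2/16$, and its interior contains a closed disc of radius $d/10$. In the plane of the triangle, the Laplacian of $f$ is at least $1000c_1$. Since $f\ge0$ at the centre, the mean of $f$ over the boundary circle is at least $250c_1(d/10)^2=\frac52c_1d^2$. By (13), this mean is at most $\max\{\delta,f(x)\}+\frac{17}{32}c_1d^2$. This proves (14).

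*Step 3: the segment carries a barrier.* By (14), each $x^k$ is within $\sqrt{\delta/c_1}$ of its projection $z^k\in\ell$. So $p_0$ is within the same distance of $z=\sum\lambda_kz^k$. Affine terms cancel in the differences below, and therefore

$$\zeta\le\bar\Gamma(p_0)-\sum_k\lambda_k\bar\Gamma(x^k)\le f(z)-\sum_k\lambda_kf(z^k)+2L(\delta/c_1)^{1/4}\le\delta+2L(\delta/c_1)^{1/4}.$$

Hence $\delta\ge\delta_0\ge2\epsilon$.

Let $r$ be the distance from $p$ to the nearer endpoint of $\ell$. Comparing $\bar\Gamma(p)$ with the linear interpolation of the values $\bar\Gamma(x^\pm)$ gives $\delta\le\epsilon+2L\sqrt r$. Thus $r\ge(\delta_0/4L)^2$. In particular $p$ lies in the open cube, and $\nabla f(p)\cdot w=0$.

*Step 4: tilting.* Put $t=\Lambda\epsilon/8\le1/2$ and $\tilde f(x)=f(x)-t\nabla f(p)\cdot(x-p)$. Then $\tilde f(x^\pm)\le\epsilon$. The lower bound on the Hessian gives, for all $x$,

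$$\tilde f(x)\ge(1-t)f(x)+t\big(\delta-c_1|x-p|^2/2\big).\tag{15}$$

Let $s=\min\{(\delta_0/4L)^2,\sqrt{\delta_0/2}\}$ and suppose $|w\cdot(x-p)|\le s$. There are two cases.

If $f(x)>\Lambda\epsilon$, then (15) gives $\tilde f(x)\ge\Lambda\epsilon/2-2t\ge2\epsilon$.

If $f(x)\le\Lambda\epsilon$, then $|x-x^+|\le2D$, and $x$ projects into $\ell$ by Step 3. By (14), $c_1|x-p|^2\le\delta+f(x)+\delta_0/2$. Now (15) gives $\tilde f(x)\ge t\delta_0/4=2\epsilon$.

So $\tilde f\ge2\epsilon$ on the whole slab. The points $x^\pm$ must lie outside it, on opposite sides. Since $\tilde f-\bar\Gamma$ is affine, the proposition follows with $c=\min(s,\Lambda^{-k_0})$. $\square$

## 6. Limit law of the covariances in an arbitrary field

We prove Theorem 1.2. The map $\Delta(h)=\langle\sigma\rangle_h-m(h)$ is bounded, and its Jacobian is $\gamma-M$. We first check that this Jacobian is $C$-Lipschitz from $|\cdot|$ to $\|\cdot\|_F$.

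For $M$, we have $dM=P\,dU\,P^\top+M\,dK\,M$, and $\|dU\|_F+\|dK\|_F\le C|dm|\le C|dh|$.

For $\gamma$, put $\xi=\sigma-\langle\sigma\rangle_h$ and let $B$ be symmetric. The derivative of $\operatorname{Tr}(B\gamma)$ in a direction $w$ is the covariance of $\xi\cdot B\xi$ and $w\cdot\xi$. Linearizing (1) gives a Poincaré inequality, and hence

$$\operatorname{Var}(\xi\cdot B\xi)\le C\big(\langle|B\xi|^2\rangle_h+\|B\|_F^2\big)\le C\|B\|_F^2 .$$

The derivative is therefore at most $C\|B\|_F|w|$, as required.

Now let $Y$ be a standard Gaussian vector, with the disorder fixed. Integration by parts gives $E[\Delta(h+tY)Y^\top]=t\,E[(\gamma-M)(h+tY)]$. By Bessel's inequality, the left side has Frobenius norm at most $\sup|\Delta|$. Thus

$$\|(\gamma-M)(h)\|_F\le C/t+Ct\sqrt N .$$

Taking $t=N^{-1/4}$ proves the first assertion.

Since also $\|M-M_0\|_F\le C$, we may replace $\gamma$ by $M_0$ and $U_i$ by $u_i=1-m_i(h)^2$ in the second assertion, at a cost $O(N^{-1/4})$. It remains to compare, uniformly in $u\in[0,1]^N$,

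$$\Theta_u=\frac1{N^2}\sum_{i\ne j}\varphi\big(\sqrt N(M_0)_{ij}\big)\qquad\text{and}\qquad\bar\Theta_u=\frac1{N^2}\sum_{i\ne j}E_z\,\varphi\Big(\frac{\beta zu_iu_j}{\sqrt{1-\alpha}}\Big).$$

As in Section 3, we evaluate $M_0$ at the projection of $J$ onto $\mathcal K_{\{1,\dots,N\}}$. Both quantities are $C$-Lipschitz in $u$ for $\|\cdot\|_\infty$, and $\Theta_u$ is $C/N$-Lipschitz in the $g_{ij}$. A deviation of $\Theta_u$ from its mean by $\eta$ has probability at most $2e^{-c\eta^2N^2}$, whereas an $\eta$-net of $[0,1]^N$ has at most $(2/\eta)^N$ points. So it suffices to show that $E\Theta_u-\bar\Theta_u\to0$ uniformly in $u$.

With probability tending to one the projection leaves $J$ unchanged, and then (6) gives

$$(M_0)_{ij}=p_ju_iu_j\;x\cdot P'e_i\qquad(i\ne j).$$

Given the minor, $\sqrt N\,x\cdot P'e_i$ is centred Gaussian with variance $\beta^2|P'e_i|^2$. Apply Proposition 3.2 with $y=N^{1/4}$, and recall that $\|P_0-P'\|_F\le C$. For a uniformly chosen pair $(i,j)$, we obtain $p_j\to1$ and $|P'e_i|^2-(1-\alpha)^{-1}\to0$ in probability, uniformly in $u$. Since $\varphi$ is bounded and Lipschitz, the theorem follows. $\square$

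## APPENDIX A

We recall here the known tools used above.

### A.1. Gaussian estimates

A $\lambda$-Lipschitz function of a standard Gaussian vector deviates from its mean, or from its median, by more than $t$ with probability at most $2e^{-t^2/2\lambda^2}$.

The Sudakov–Fernique inequality concerns centred Gaussian processes with $E(X_s-X_t)^2\le E(Y_s-Y_t)^2$. It states that $E\sup_t(X_t+a_t)\le E\sup_t(Y_t+a_t)$ for every deterministic $(a_t)$.

These two facts give the classical bound $\mathbb P(\sqrt N\|G_S\|\ge2\sqrt n+t)\le2e^{-t^2/4}$. Taking $t=\sqrt N$ for the full matrix gives the first part of (2). Taking $t^2=20N\varepsilon_n^2$ and summing over $S$ gives the second.

The next lemma is Dudley's chaining argument for vector-valued functions.

**LEMMA A.1.** *Let $p\in\{2,4\}$ and $d\le n^{p/2}$. For $u\in[0,1]^n$, let $\Phi_u$ be an $\mathbb R^d$-valued function of a standard Gaussian vector, continuous in $u$. Suppose that, for the Euclidean norms, $\Phi_0$ is $\lambda$-Lipschitz and $\Phi_u-\Phi_{u'}$ is $\lambda\|u-u'\|_\infty$-Lipschitz. Then for $t\ge\sqrt n$,*

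$$\mathbb P\big(\sup_u\|\Phi_u-E\Phi_u\|_p>C\lambda t\big)\le e^{-t^2}.$$

PROOF. If $\Phi$ is $\lambda$-Lipschitz, concentration of each coordinate gives $E\|\Phi-E\Phi\|_p\le C\lambda\sqrt n$. This norm is itself $\lambda$-Lipschitz. So for $s\ge\sqrt n$ it exceeds $C\lambda s$ with probability at most $e^{-s^2}$.

Let $u^{(k)}$ be $u$ rounded down to $2^{-k}\mathbb Z^n$, so that $u^{(-1)}=0$. For $k\ge0$ there are at most $e^{(k+1)n}$ increments $\Phi_{u^{(k)}}-\Phi_{u^{(k-1)}}$, and each is $2^{-k}\lambda$-Lipschitz. Apply the preceding bound to them with $s=(k+3)t$, and to $\Phi_0$ with $s=2t$. Summing gives the result. $\square$

### A.2. From covariances to entropy

The following is due to Chen and Eldan [12] (see also [3]). We include the argument for the form that we use.

**PROPOSITION A.2.** *Suppose that the Ising measures with interaction $tJ$ have covariance at most $\chi I$, for all $t\in[0,1]$ and all fields. Then (1) holds with $C=e^{2\|J\|\chi}$.*

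PROOF. Put $B=J+\|J\|I\succeq0$. Let $\sigma\sim\mu_h$, and let $W$ be an independent Brownian motion. The conditional law $\nu_t$ of $\sigma$ given $(sB^{1/2}\sigma+W_s)_{s\le t}$ is a martingale. It is an Ising measure with interaction $(1-t)J$.

Let $v_t$ be the difference between the means of $f\nu_t/\nu_t(f)$ and of $\nu_t$. By Itô's formula, $\operatorname{Ent}_{\nu_t}f$ has drift $-\frac12\nu_t(f)|B^{1/2}v_t|^2$. The covariance bound in all fields makes $\nu_t$ subgaussian with variance proxy $\chi$. By the entropy inequality, $\nu_t(f)|v_t|^2\le2\chi\operatorname{Ent}_{\nu_t}f$. Hence

$$\operatorname{Ent}_{\mu_h}f\le e^{\|B\|\chi}\,E\operatorname{Ent}_{\nu_1}f .$$

The measure $\nu_1$ is a product, so it satisfies (1) with constant $1$. The sum on the right of (1) is a concave function of the measure, and Jensen's inequality concludes. $\square$

### A.3. The pinning lemma

Let $\nu$ be any probability measure on $\{-1,1\}^N$. By [24, 27], there is a set of at most $\sqrt N$ sites such that, after conditioning on their spins, the covariance matrix has mean squared Frobenius norm at most $CN^{3/2}$.

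Indeed, take independent uniform sites $j,i_1,i_2,\dots$. The mutual informations of $\sigma_j$ and $\sigma_{i_l}$ given $\sigma_{i_1},\dots,\sigma_{i_{l-1}}$ sum to at most $\log2$. By Pinsker's inequality, each of them is at least half the corresponding mean squared conditional covariance.

## APPENDIX B

PROOF OF LEMMA 2.2. Let $\beta<0.6$. We apply the Sudakov–Fernique inequality to the TAP Hessian, as in [10]. For $|v|^2=|v'|^2=N$, we have $E(v\cdot\tilde Gv-v'\cdot\tilde Gv')^2\le4|v-v'|^2$. To bound $\kappa$ from below, we may therefore replace $v\cdot Gv$ by $2y\cdot v$, with $y$ a standard Gaussian vector. At a cost $o(N)$, we normalize $|y|^2=N$. Put

$$\rho=\frac1N\sum u_i,\qquad X=\frac1N\sum\frac{v_i^2}{u_i}\ge1,\qquad\tau=\frac1N\sum u_iy_i^2\le1 .$$

By Cauchy–Schwarz, $(m\cdot v)^2\le N^2\rho(X-1)$ and $y\cdot v\le N\min(1,\sqrt{X\tau})$. So it suffices to bound from below

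$$1+\beta^2\rho+(1-2\beta^2\rho)(X-1)-2\beta\min(1,\sqrt{X\tau}).$$

Note that $1-2\beta^2\rho>0$. If $2\beta^2\rho\ge1-\beta$, the expression is at least $(3-5\beta)/2>0$.

Otherwise, the inequality $2\sqrt{X\tau}\le2\sqrt\tau+X-1$ shows that it is at least $1+\beta^2\rho-2\beta\sqrt\tau$. With $a=3/4$, we have $2\beta\sqrt\tau\le a^2+\beta^2\tau/a^2$. The expression is therefore at least

$$1-a^2-\frac{\beta^2}{a^2N}\sum_i(y_i^2-a^2)_+ .$$

Since $E(z^2-a^2)_+=0.6500\ldots$, the limit exceeds $0.4375-0.64\times0.66>0$.

Now let $\beta=0.65$. Let $y$ be the top eigenvector of $\tilde G$, with $|y|^2=N$ and a random sign. It is uniform on the sphere, and its eigenvalue tends to $2$. Put $v_i=y_i\mathbf 1_{\{|y_i|>0.6\}}$ and

$$\rho=\mathbb P(|z|>0.6)=0.54850\ldots,\qquad\tau=E[z^2;|z|>0.6]=0.94837\ldots$$

Then $|v|^2/N=v\cdot y/N\to\tau$. Given $y$ and the spectrum, the other eigenvectors form a uniform orthonormal basis of $y^\perp$, and the mean of their eigenvalues tends to $0$. So $v\cdot Gv/|v|^2\to2\tau$ in probability.

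Take $m_i=0$ on the support of $v$, and let $|m_i|\to1$ elsewhere. We obtain

$$\kappa(0.65)\le1+0.4225\,\rho-1.3\,\tau<-0.001 .\qquad\square$$

PROOF OF PROPOSITION 5.2. Bounds of this type are due to Chen, Panchenko and Subag [11] and to Belius [6]. The idea that nearly uncorrelated states give enough concentration for a union bound over $m$ is taken from [11]. We give a direct proof of the version needed here.

Let $\nu$ be a probability measure on $\{-1,1\}^N$ with mean $m_\nu$, covariance $\gamma_\nu$ and Shannon entropy $\mathcal S(\nu)$. Let $\pi_m$ be the product measure with mean $m$. Then

$$\nu\big(\tfrac12\sigma\cdot J\sigma+h\cdot\sigma\big)+\mathcal S(\nu)=h\cdot m_\nu-\Gamma(m_\nu)+W(\nu),\tag{16}$$

where

$$W(\nu)=\tfrac12\operatorname{Tr}(J\gamma_\nu)-\mathrm{KL}(\nu\,|\,\pi_{m_\nu})-\tfrac\theta4(N-|m_\nu|^2)^2 .$$

Let $1/r$ be a large integer. For each of the $r^{-N}$ points $y\in\{-1+r,-1+3r,\dots,1-r\}^N$, put

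$$\mathcal N_y=\{\nu:\ |m_\nu-y|\le r\sqrt N,\ \|\gamma_\nu\|_F\le r^2N\},\qquad W_y=\sup_{\nu\in\mathcal N_y}W(\nu).$$

We claim that eventually

$$|W_y|\le CrN\quad\text{for all }y,\tag{17}$$

with $C$ independent of $r$. The variable $W_y$ is $r^2\sqrt N$-Lipschitz in the $g_{ij}$. It deviates from its median by $rN$ with probability at most $2e^{-N/2r^2}$, which is small enough for a union bound over $y$. So it suffices to prove (17) for a single $y$, with probability tending to one uniformly in $y$.

Write $\xi=\sigma-y$ and $H(\xi)=\frac12\xi\cdot J\xi$. For $\nu\in\mathcal N_y$, under (2),

$$\begin{gathered}\nu(H)=\tfrac12\operatorname{Tr}(J\gamma_\nu)+O(r^2N),\qquad\nu(|\xi|^4)=(N-|m_\nu|^2)^2+O(r^2N^2),\\ 0\le\mathrm{KL}(\nu\,|\,\pi_y)-\mathrm{KL}(\nu\,|\,\pi_{m_\nu})\le\sum_i\frac{(m_{\nu,i}-y_i)^2}{1-y_i^2}\le rN .\end{gathered}\tag{18}$$

*Upper bound in (17).* We have $Ee^{H(\xi)}\le e^{\theta|\xi|^4/4}$. So with probability at least $1-e^{-rN}$,

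$$\log\pi_y\big(e^{H-\theta|\xi|^4/4}\big)\le rN .$$

The entropy inequality then gives $\nu(H)-\frac\theta4\nu(|\xi|^4)-\mathrm{KL}(\nu\,|\,\pi_y)\le rN$ for all $\nu$. By (18), $W_y\le CrN$.

*Lower bound in (17).* Let $\mathcal B=\{\sigma:|y\cdot\xi|\le2\sqrt N\}$, so that $\pi_y(\mathcal B)\ge3/4$. Put

$$Y=\pi_y(\mathbf 1_{\mathcal B}e^H),\qquad\nu=Y^{-1}\mathbf 1_{\mathcal B}e^H\pi_y,\qquad\Omega=\tfrac\theta4(N-|y|^2)^2 .$$

For $\sigma,\sigma'\in\mathcal B$ we have

$$\tfrac12\operatorname{Var}H(\xi)=\Omega+O(\sqrt N),\qquad\operatorname{Cov}(H(\xi),H(\xi'))\le\tfrac\theta2(\xi\cdot\xi')^2,\qquad\xi\cdot\xi'=\sigma\cdot\sigma'-|y|^2+O(\sqrt N).$$

Under $\pi_y^{\otimes2}$, the variable $\sigma\cdot\sigma'-|y|^2$ is a centred sum of $N$ independent signs. It is therefore subgaussian with variance proxy $N$. With $\lambda=(1-\beta^2)/4$ we have $\beta^2/2+\lambda<1/2$, and so

$$EY\ge e^{\Omega-C\sqrt N},\qquad E\big[Y^2\,\nu^{\otimes2}\big(e^{\lambda(\xi\cdot\xi')^2/N}\big)\big]\le e^{2\Omega+C\sqrt N}.$$

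By the Paley–Zygmund inequality, $\log Y\ge\Omega-C\sqrt N$ with probability at least $e^{-C\sqrt N}$. Since $\log Y$ is $C\sqrt N$-Lipschitz, $\log Y\ge\Omega-N^{4/5}$ with probability tending to one. The inequalities of Markov and Jensen then give, with probability tending to one,

$$\|\gamma_\nu\|_F^2+|m_\nu-y|^4\le\nu^{\otimes2}\big((\xi\cdot\xi')^2\big)\le CN^{9/5}.$$

Thus $\nu\in\mathcal N_y$. Since $\nu(H)-\mathrm{KL}(\nu\,|\,\pi_y)=\log Y$, (18) gives $W_y\ge-CrN$. This proves (17).

*The bound on $Z_{\mathcal C}$.* For $\nu=\mu_h(\cdot\,|\,\mathcal C)$, the left side of (16) equals $\log Z_{\mathcal C}(h)$. Decompose $\nu$ by the pinning lemma. Its entropy exceeds the mean entropy of the pieces by at most $\sqrt N$, and the mean of each piece lies in $\mathcal C$.

The pieces whose covariance has Frobenius norm above $r^2N$ have total mass $o(1)$, and they satisfy $W\le\|J\|N/2$. The other pieces satisfy $W\le CrN$ by (17). Averaging (16) over the pieces proves the bound, for $r$ small.

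*The bound on $Z$.* Given $m$, (17) provides $\nu$ with $|m_\nu-m|\le2r\sqrt N$ and $W(\nu)\ge-CrN$. We move its mean exactly to $m$ by random flips. If $m_i>m_{\nu,i}$, change a spin $-1$ at site $i$ to $+1$ with probability $(m_i-m_{\nu,i})/(1-m_{\nu,i})$, and proceed symmetrically if $m_i<m_{\nu,i}$.

The expected number of flips is at most $rN$. So the mean of $\frac12\sigma\cdot J\sigma$ changes by $O(\sqrt rN)$. The entropy changes by at most the entropy of the set of flipped sites, which is also $O(\sqrt rN)$. Finally, $|\Gamma(m)-\Gamma(m_\nu)|\le C\sqrt rN$.

The Gibbs variational principle for the modified measure, together with (16), gives $\log Z(h)\ge h\cdot m-\Gamma(m)-C\sqrt rN$ for every $h$. Taking $r$ small completes the proof. $\square$
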